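# Operator norms over finite fields and the optimal algebraic regularity lemma at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the operator norm of any matrix of trace functions over a finite field grows like an integer power of $\sqrt q$, with a constant depending only on the complexity. So any gain over a bound $q^{j/2}$ that holds along the extensions of the field improves itself to a gain of $\sqrt q$. We deduce the optimal exponent in Tao's algebraic regularity lemma, answering his question, and in the arithmetic version of Pillay and Stonestrom. We then remove the density assumption from both lemmas and keep the optimal exponent. Consequences include a Weil bound for representations of non-abelian algebraic groups, and an Elekes–Szabó theorem in all finite fields down to the subfield threshold $\sqrt q$.

## 1. Introduction

Throughout, $F$ is a finite field with $q$ elements and $F_n$ is its extension of degree $n$. A set is *definable of complexity at most $M$* if it is defined by a ring formula of length at most $M$, with parameters. The complexity of a variety is that of its equations. We write $\|\cdot\|$ for the $\ell^2$ norm of a vector or the operator norm of a matrix, for counting measure. The adjacency matrix of $E\subseteq X\times Y$ is $1_E$.

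### Previous results

Tao's algebraic regularity lemma [T, Lemma 5] partitions a dense definable graph into boundedly many pairs, each regular with error $O(q^{-1/4})$. Pillay and Starchenko [PSta], and independently Hrushovski, removed his assumption of large characteristic. Chevalier and Levi [CL] extended the lemma to hypergraphs. In his discussion of the Paley graph, Tao raised the question whether $1/4$ can always be replaced by $1/2$. Pillay and Stonestrom [PSto] proved a version for definable groups, with Fourier coefficients $O(q^{-1/8})$. The exponent $1/2$ was known for additive and multiplicative characters [Ko].

These lemmas say nothing about sparse graphs. There, optimal spectral bounds have been proved one family at a time. Examples are points and lines [V], graphs with explicit representation theory [GT], and graphs related to Hecke operators [Sp]. Even for special families of plane curves, recent bounds are $q^{5/6}$ [AC] and $q^{5/8}$ [Y], where one expects $q^{1/2}$.

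Tao's motivation was the Elekes–Rónyai problem [ER] over finite fields, studied earlier by Bukh and Tsimerman [BT]. He proved that in large characteristic, a polynomial that is neither additive nor multiplicative satisfies $|P(A_1,A_2)|\gg q$ once $|A_1||A_2|\ge Cq^{15/8}$. For prime fields, strong incidence upper bounds are now available from Lewko [Lew] and Le Quang-Ham [Le]. For $m$ points and $n$ curves they contain a term $mn/p$, where $p$ is the characteristic. They therefore do not treat large sets in general finite fields, and they do not give asymptotic formulas.

### New results

Trace functions and their complexity are defined in §2. They include point counts and exponential sums in algebraic families.

**Theorem A (integrality of operator norms).** *Let $T$ be a nonzero trace function of complexity at most $M$ on $\mathbb A^d\times\mathbb A^d$ over $F$. Let $T_n$ be the matrix of its values on $F_n^d\times F_n^d$. There is an **integer** $w$ such that*
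$$\|T_n\|\le C_d\,M\,q^{nw/2}\quad\text{for all }n\ge1,\qquad \limsup_{n\to\infty}q^{-nw/2}\|T_n\|>0 .$$
*Here $C_d$ depends only on $d$. In particular, if $\|T_n\|\to0$, then $\|T_1\|\le C_dMq^{-1/2}$.*

For example, let $\psi$ be a nontrivial additive character, and let $P(x,y)$ have degree less than the characteristic and not be of the form $g(x)+h(y)$. Cauchy–Schwarz and Weil's bound show that the matrix $\psi(P(x,y))$ has norm $O(q^{3/4})$, and likewise over every extension. So $w\le 3/2$, hence $w\le1$, and the norm is $O_{\deg P}(q^{1/2})$. This is optimal. In the same way, the spectral bound $q^{5/8}$ of [Y] becomes $q^{1/2}$.

In Theorems B–E the characteristic is arbitrary. The given data have complexity at most $M$, and $C$ depends only on $M$.

**Theorem B (optimal dense regularity).**

1. *Let $X,Y\neq\varnothing$ and $E\subseteq X\times Y$ be definable. There are partitions $X=\bigsqcup X_i$ and $Y=\bigsqcup Y_j$ into definable sets of complexity at most $C$ and relative size at least $1/C$ such that*
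$$\Big\|1_E-\sum_{i,j}\delta_{ij}1_{X_i\times Y_j}\Big\|\le Cq^{-1/2}\sqrt{|X||Y|},$$
*where $\delta_{ij}$ is the density of $E$ in $X_i\times Y_j$.*
2. *Let $G$ be a definable group and let $D\subseteq G$ be definable. There is a definable normal subgroup $H$, of index and complexity at most $C$, such that*
$$\Big\|\sum_{h\in H\cap Dg}\pi(h)\Big\|\le Cq^{-1/2}|H|$$
*for all $g\in G$ and all nontrivial irreducible unitary representations $\pi$ of $H$.*

The next theorem says that every definable graph, however sparse, is a union of expanders with bounded overlap.

**Theorem C (graphs of any density).** *Every definable $E\subseteq F^d\times F^d$ has a partition into definable sets $E_\alpha$ of complexity at most $C$ with the following properties. Let $X_\alpha,Y_\alpha$ be the projections of $E_\alpha$, and let $\delta_\alpha=|E_\alpha|/(|X_\alpha||Y_\alpha|)$. Every point lies in at most $C$ of the $X_\alpha$ and at most $C$ of the $Y_\alpha$, and*
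$$\big\|1_{E_\alpha}-\delta_\alpha1_{X_\alpha\times Y_\alpha}\big\|\le Cq^{-1/2}\,\big\|\delta_\alpha1_{X_\alpha\times Y_\alpha}\big\|.$$

A perfect matching shows that the number of pieces cannot be bounded. Proposition 5.1 gives a geometric condition under which boundedly many pieces suffice, away from a proper subvariety.

**Theorem D (subsets of groups of any density).**

1. *Let $G$ be a definable group and let $D\subseteq G$ be definable. There is a partition of $D$ into at most $C$ definable sets $D_i$, each contained in a coset $g_iH_i$ of a definable subgroup, all of complexity at most $C$, such that for every unitary representation $\pi$ of $G$,*
$$\Big\|\frac1{|D_i|}\sum_{g\in D_i}\pi(g)-\frac1{|H_i|}\sum_{g\in g_iH_i}\pi(g)\Big\|\le Cq^{-1/2}.$$
2. *(Non-abelian Weil bound.) Let $\mathbf G\subseteq \mathrm{GL}_N$ be a connected algebraic group over $F$. Let $V\subseteq\mathbf G$ be a geometrically irreducible closed $F$-subvariety that lies in no coset of a proper closed subgroup of $\mathbf G_{\bar F}$. Then every irreducible unitary representation $\pi$ of $\mathbf G(F)$ whose image has more than $C$ elements satisfies*
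$$\Big\|\sum_{g\in V(F)}\pi(g)\Big\|\le Cq^{\dim V-1/2}.$$

For $\mathrm{SL}_N$, part 2 covers all nontrivial irreducible $\pi$, because $\mathrm{SL}_N(F)$ is quasisimple for $q\geq4$. So for every such curve $V\subset \mathrm{SL}_N$, the Cayley graph has degree of order $q$ and nontrivial singular values $O(\sqrt q)$. It is Ramanujan up to a constant factor. The Paley graph shows that the exponent $1/2$ in Theorems B, C and D(1) is optimal.

Now let $V\subset\mathbb A^3$ be defined by an absolutely irreducible polynomial over $F$ that involves all three variables. Call $V$ *group-like* if the following holds over some algebraically closed field $L\supseteq F$. The coordinates $x,y,z$ of a generic point are interalgebraic over $L$ with $\xi,\eta,\xi+\eta$ respectively, for points $\xi,\eta$ of a connected one-dimensional algebraic group over $L$. This condition is symmetric in the coordinates. By Bézout's theorem, $V$ contains boundedly many lines parallel to a coordinate axis. Let $V^0$ be their complement in $V$.

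**Theorem E (Elekes–Szabó in finite fields).** *Suppose $V$ is not group-like. There are three partitions of $F$ into definable sets of complexity at most $C$ and size at least $q/C$ such that, for all $A_1,A_2,A_3\subseteq F$,*
$$|V^0\cap(A_1\times A_2\times A_3)|=\sum_{U_1,U_2,U_3}\delta_{U_1U_2U_3}\prod_{i=1}^3|A_i\cap U_i|+O_M\Big(q^{1/4}\sqrt{|A_1||A_2||A_3|}\Big).$$
*Here $U_i$ runs over the $i$th partition, and $\delta_{U_1U_2U_3}=O_M(1/q)$ is the density of $V^0$ in $U_1\times U_2\times U_3$.*

**Corollary F.** *For each $d$ there is $C$ with the following property. Let $\operatorname{char}F\ge C$, and let $P\in F[x,y]$ have degree at most $d$. Suppose $P$ is not of the form $Q(g(x)+h(y))$ or $Q(g(x)h(y))$ with polynomials over $\bar F$. Then, whenever $|A_1|,|A_2|\ge C$,*
$$|P(A_1,A_2)|\ge C^{-1}\min\big(q,\ |A_1||A_2|/\sqrt q\big).$$

This lowers Tao's threshold from $q^{15/8}$ to $q^{3/2}$. It also gives $|P(A,A)|\gg q^{\varepsilon}|A|$ for $q^{1/2+\varepsilon}\le|A|\le q^{1-\varepsilon}$. Subfields of size $\sqrt q$ show that this range, and the exponent $1/4$ in Theorem E, are optimal for general finite fields.

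The constant in Theorem A is effective. The other results use compactness, and we do not compute their constants.

## 2. Proof of Theorem A

Fix a prime $\ell\ne\operatorname{char}F$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. "Mixed" means mixed with integer weights, as in [D, §1.2]. A *trace function* on $\mathbb A^d$ is a family $f=(f_n:F_n^d\to\mathbb C)_{n\ge1}$ of the form
$$f=\sum_i a_it_{K_i}.$$
The sum is finite, $a_i\in\mathbb C$, and $t_{K_i}$ is the Frobenius trace of a bounded mixed constructible complex $K_i$.

We use two published inputs.

**Weights** [D, Theorem 3.3.1]. Mixed complexes are stable under tensor product, pullback and $R\varphi_!$. If a sheaf $\mathcal L$ on $U$ is pure of weight $v$, then $H^i_c(U_{\bar F},\mathcal L)$ has weights at most $v+i$. By the Grothendieck trace formula, the three operations correspond to product, composition and summation over fibres.

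**Complexity** [S, Theorem 1.1 and the definitions preceding it]. Each complex $K$ on an affine space has a geometric invariant $c(K)\ge\sum_i\dim H^i_c(K)$. For polynomial maps $\varphi$ between affine spaces,
$$c(K\otimes K')\ll c(K)c(K'),\qquad c(\varphi^*K)\ll c(K),\qquad c(R\varphi_!K)\ll c(K).\tag{2.1}$$
The constants depend only on the dimensions and on $\deg\varphi$.

We say that $f$ has *complexity at most $M$* if both $f$ and $\bar f$ have expressions as above with $\sum|a_i|c(K_i)\le M$.

The first lemma is a form of the usual orthogonality relations for trace functions; compare [S, Theorem 1.2].

**Lemma 2.1.** *For every nonzero trace function $f$ there is an integer $w(f)$ with*
$$0<\limsup_{n\to\infty}q^{-nw(f)}\sum_x|f_n(x)|^2<\infty .$$

*Proof.* Stratify affine space into smooth connected $F$-varieties on which the pure graded pieces of all cohomology sheaves of the $K_i$ are lisse. The sum is additive over strata and its terms are nonnegative. So it suffices to treat one stratum $U$ on which $f\neq0$. Let $e=\dim U$.

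On $U$, write $f=\sum c_it_{\mathcal L_i}$, where $c_i\ne0$ and the $\mathcal L_i$ are pairwise non-isomorphic irreducible lisse sheaves, each pure of integer weight. Let $v$ be the largest weight, and let $g$ be the sum of the terms of weight $v$. Pointwise bounds give
$$\|g_n\|^2=O(q^{n(e+v)}),\qquad \|f_n-g_n\|^2=O(q^{n(e+v-1)}).$$

For $\mathcal L_j$ of weight $v$ we have $\overline{t_{\mathcal L_j}}=q^{nv}t_{\mathcal L_j^\vee}$ on $U(F_n)$. The trace formula and Deligne's bound give
$$q^{-n(e+v)}\|g_n\|^2=\sum_{i,j}c_i\bar c_j\operatorname{tr}(\Phi_{ij}^n)+O(q^{-n/2}).$$
Here $i,j$ run over the terms of weight $v$, and $\Phi_{ij}$ is Frobenius on $H_c^{2e}(U_{\bar F},\mathcal L_i\otimes\mathcal L_j^\vee)(e)$.

By Poincaré duality this space is dual to $\operatorname{Hom}_{U_{\bar F}}(\mathcal L_i,\mathcal L_j)$. So the eigenvalues of $\Phi_{ij}$ have modulus $1$. The eigenvalue $1$ occurs exactly when $\operatorname{Hom}_U(\mathcal L_i,\mathcal L_j)\ne0$, that is, when $i=j$. The Cesàro limit of $\operatorname{tr}(\Phi_{ij}^n)$ is the multiplicity of this eigenvalue. Hence the Cesàro limit of $q^{-n(e+v)}\|g_n\|^2$ is at least $\sum|c_i|^2>0$. The required integer for $U$ is $e+v$. ∎

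**Lemma 2.2.** *Let $\sigma(n)=\sum_j b_j\alpha_j^n$ be a finite sum with $\sigma(n)=O(R^n)$. Then $|\sigma(n)|\le R^n\sum_j|b_j|$ for all $n\ge1$.*

*Proof.* Collect equal $\alpha_j$ and delete zero terms. This does not increase $\sum|b_j|$. Suppose $\rho=\max|\alpha_j|>R$. Then $\rho^{-2n}|\sigma(n)|^2$ has Cesàro limit $\sum_{|\alpha_j|=\rho}|b_j|^2>0$, a contradiction. ∎

*Proof of Theorem A.* Let $T^{(m)}=TT^*TT^*\cdots$ be the alternating matrix product with $m$ factors. It is a nonzero trace function on $\mathbb A^{2d}$. Put
$$\sigma_m(n)=\sum_{x,y}|T_n^{(m)}(x,y)|^2=\operatorname{tr}\,(T_nT_n^*)^m,\qquad w_m=w(T^{(m)})\in\mathbb Z .$$
Since $\sigma_m(n)$ is the sum of the $2m$th powers of the singular values of $T_n$,
$$\|T_n\|^{2m}\le\sigma_m(n),\qquad \sigma_{m+1}(n)\le\|T_n\|^2\sigma_m(n)\le\sigma_1(n)\sigma_m(n).\tag{2.2}$$
Thus the integers $w_{m+1}-w_m$ are at most $w_1$. Let $w$ be their maximum.

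Choose $m$ with $w_{m+1}=w_m+w$. If $\|T_n\|^2=o(q^{nw})$, then (2.2) gives $\sigma_{m+1}(n)=o(q^{nw_{m+1}})$, contrary to Lemma 2.1. This proves the lower bound.

For the upper bound, note that matrix multiplication corresponds to
$$K\circ K'=Rp_{13!}(p_{12}^*K\otimes p_{23}^*K'),$$
where $p_{ij}:\mathbb A^{3d}\to\mathbb A^{2d}$ are the projections. By (2.1), $c(K\circ K')\ll_d c(K)c(K')$. Apply this $2m-1$ times, restrict to the diagonal, and use the trace formula. We obtain
$$\sigma_m(n)=\sum_jb_j\alpha_j^n,\qquad\sum_j|b_j|\le(C_dM)^{2m},$$
with $C_d$ independent of $m$. As $\sigma_m(n)=O(q^{nw_m})$, Lemma 2.2 gives, for all $m$ and $n$,
$$\|T_n\|^{2m}\le(C_dM)^{2m}q^{nw_m}\le (C_dM)^{2m}q^{n(w_1+(m-1)w)}.$$
Fix $n$, take $2m$th roots, and let $m\to\infty$.

Finally, if $\|T_n\|\to0$, the lower bound forces $w<0$, so $w\le-1$. ∎

## 3. Definable sets

We use the theorem of Chatzidakis, van den Dries and Macintyre [CDM]. For each formula $\phi(x,t)$ there are finitely many pairs $(e,\mu)\in\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ such that every nonempty $\phi(F,t)$ has size $\mu q^e(1+O(q^{-1/2}))$ for one of the pairs. We call $e$ the *dimension* and $\mu$ the *measure*. The set of $t$ giving each pair is uniformly definable. Over a pseudofinite field, $e$ is the dimension of the Zariski closure. We put $\dim\varnothing=-\infty$.

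A *counting family* assigns to each sufficiently large finite field $F$ a function
$$x\longmapsto\sum_i a_i\,q^{v_i/2}\,\#\{z\in F^{r_i}:g_i(x,z)=0\}.$$
The finitely many $a_i\in\mathbb R$, $v_i\in\mathbb Z$ and tuples $g_i$ of integer polynomials are fixed. Counting families are closed under sums, products and summation over variables.

The indicator of any formula is a counting family. Indeed, by Kiefe's theorem [Ki], in large finite fields the formula is equivalent to a Boolean combination of formulas $\exists z\,g(x,z)=0$, with $z$ a single variable. Let $N(x)$ count the roots of $g(x,\cdot)$, and let $I(x)$ indicate that $g(x,\cdot)$ is the zero polynomial. Choose a real polynomial $h$ with $h(0)=0$ and $h(1)=\dots=h(\deg_z g)=1$. Then $\exists z\,g(x,z)=0$ has indicator $I+(1-I)h(N)$.

**Proposition 3.1.** *Let $K_{F,t}(x,y)$ be a counting family in $(x,y,t)$, viewed as a matrix in $(x,y)$. If $\max_t\|K_{F,t}\|\to0$ as $q\to\infty$, then $\max_t\|K_{F,t}\|=O(q^{-1/2})$.*

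*Proof.* Fix a large $F$ and a tuple $t$ in $F$, and pad the matrix with zeros to make it square. The indicator of $g_i=0$ is the trace of the pullback under $g_i$ of the skyscraper sheaf at $0$. Summation over $z$ is a direct image with compact support. The factor $q^{nv_i/2}$ is a geometrically constant twist of weight $v_i$. By (2.1), $(K_{F_n,t})_n$ is a real trace function of complexity bounded independently of $F$ and $t$. Its norms tend to $0$. Apply Theorem A. ∎

**Convention.** Theorems B–E are trivial for bounded $q$. If one of them fails, there is a sequence of counterexamples with $M$ fixed and $C,q\to\infty$. We pass to a nonprincipal ultraproduct $\mathbf F$ of these fields. It is a perfect pseudofinite field.

By Łoś's theorem, a definable set or variety over $\mathbf F$ represents a sequence of such objects of bounded complexity. Cardinalities and norms refer to that sequence, and $O(\cdot)$ and $o(\cdot)$ are taken along the ultrafilter. It suffices to construct the required definable objects over $\mathbf F$ and prove the estimates in this sense.

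## 4. Graphs in which walks spread out

Let $X,Y\neq\varnothing$ and $E\subseteq X\times Y$ be definable over $\mathbf F$, and let $a=\dim X$. Fix integers $u,v\ge0$ such that all neighbourhoods of points of $X$ have dimension at most $u$, and all neighbourhoods of points of $Y$ have dimension at most $v$. Put
$$s=u+v,\qquad T=q^{-s/2}1_E,\qquad S=TT^*.$$
The Schur test gives $\|T\|=O(1)$.

For $m\ge1$, let $W(x,x')$ be the set of walks of length $2m$ from $x\in X$ to $x'\in X$. Then $S^m(x,x')=q^{-ms}|W(x,x')|$. Call the pair $(x,x')$, and every walk joining it, *heavy* if $\dim W(x,x')>ms-a$.

We say that $E$ *spreads on $X$* if, for some $m$ and every $x\in X$, the heavy walks starting at $x$ form a set of dimension less than $ms$.

Assume this holds. Let $\beta(x,x')$ be the measure of $W(x,x')$ if its dimension is exactly $ms-a$, and $0$ otherwise. Then $\beta$ is symmetric and has finitely many level sets, all definable. Put $B=q^{-a}\beta$. Its Hilbert–Schmidt norm $\|B\|_{\rm HS}$ is $O(1)$, and
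$$\|S^m-B\|=O(q^{-1/2}).\tag{4.1}$$
Indeed, on non-heavy pairs the entries of $S^m-B$ are $O(q^{-a-1/2})$. On heavy pairs they form a nonnegative symmetric matrix with row sums $O(q^{-1})$.

Call a finite definable partition of $X$ *full* if all its cells have dimension $a$. We write $\Pi$ for the orthogonal projection onto functions constant on its cells.

**Proposition 4.1.** *Suppose $E$ spreads on $X$.*

1. *There is a full partition with $\|(1-\Pi)B\|=o(1)$. One partition can be chosen for finitely many graphs that spread on $X$.*
2. *Every such partition satisfies $\|(1-\Pi)T\|=O(q^{-1/2})$.*

*Proof.* (1) A matrix $R$ on $X\times X$ with entries in $[-1,1]$ satisfies
$$\|R\|^4\le\operatorname{tr}(RR^*)^2\le4|X|^2\max_{A,A'\subseteq X}\Big|\sum_{A\times A'}R\Big|.\tag{4.2}$$
For the second inequality, fix two adjacent vertices of the 4-cycle in the trace, and sum over the other two.

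Apply the known algebraic regularity lemma [T, PSta] to every level set of $\beta$. For each level set it gives finite definable partitions of the two factors such that the indicator minus its block averages has sum $o(|X|^2)$ on every rectangle. Take the common refinement of the partitions of the first factor. By (4.2), $\|B-B'\|=o(1)$ for a matrix $B'$ with entries $O(q^{-a})$ whose columns are constant on cells.

Merge all cells of dimension less than $a$ into one cell of dimension $a$. To keep the columns of $B'$ constant on cells we change $O(q^{a-1})$ rows, at Hilbert–Schmidt cost $o(1)$. Now $(1-\Pi)B'=0$. The same proof treats finitely many graphs at once.

(2) Let the cells be $X_i$, with measures $\mu_i$. Put
$$\Delta=\|(1-\Pi)B^2\|_{\rm HS}^2=\operatorname{tr}B^4-\sum_i\frac1{|X_i|}\sum_{x,x'\in X_i}B^4(x,x').$$
Expand $\beta$ into its level sets. By [CDM], $\Delta=\Delta_0+O(q^{-1/2})$, where the constant $\Delta_0$ is determined by the dimensions and measures of finitely many definable subsets of $X$, $X^4$ and $X^5$. Since
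$$\Delta\le\|(1-\Pi)B\|^2\|B\|_{\rm HS}^2=o(1),$$
we have $\Delta_0=0$.

Let $f$ be a unit vector with $\Pi f=0$. As $S$ is positive semidefinite, Jensen's inequality and (4.1) give
$$\|T^*f\|^{4m}=\langle Sf,f\rangle^{2m}\le\langle S^{2m}f,f\rangle\le\Delta^{1/2}+O(q^{-1/2}).$$
Hence
$$\|(1-\Pi)T\|=O(q^{-1/(16m)}).\tag{4.3}$$

To improve this we need it uniformly in a definable family. Let $t$ list the parameters defining $X,Y,E$ and the $X_i$. By [CDM], one formula $\theta(t)$ expresses all of the following:

- $E\subseteq X\times Y$, and the $X_i$ partition $X$ and have dimension $a$ and measure $\mu_i$;
- the neighbourhood bounds and the spreading condition hold with the given $u,v,m$;
- the finitely many sets that determine $\Delta_0$ have their present dimensions and measures.

In the last condition we include a level set of $\beta$ for every value allowed by [CDM], even if it is empty. These facts imply $\Delta_0=0$, and the derivation of (4.3) used nothing else. So (4.3) holds uniformly for all large finite fields and all parameters satisfying $\theta$.

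Put $\Pi'=\sum_i(\mu_iq^a)^{-1}1_{X_i\times X_i}$, so that $\|\Pi-\Pi'\|=O(q^{-1/2})$. Then $1_{\theta}(t)\,(T-\Pi'T)$ is a counting family whose norm tends to $0$ uniformly. By Proposition 3.1 its norm is $O(q^{-1/2})$. By Łoś's theorem, $\theta$ holds along our sequence. ∎

Suppose $E$ spreads on both $X$ and $Y$. Since
$$T-\Pi_XT\Pi_Y=(1-\Pi_X)T+\Pi_XT(1-\Pi_Y),$$
we obtain full partitions with
$$\Big\|1_E-\sum\delta_{ij}1_{X_i\times Y_j}\Big\|=O(q^{(s-1)/2}),\tag{4.4}$$
where the $\delta_{ij}$ are the edge densities.

*Proof of Theorem B(1).* Take $u=\dim Y$, $v=\dim X$ and $m=1$. There are no heavy walks on either side, so (4.4) applies. ∎

## 5. Sparse graphs

Let $Z\subseteq\mathbb A^d\times\mathbb A^d$ be a geometrically irreducible closed subvariety over a perfect field $K$, with generic point $(x,y)$. Call $Z$ *primitive* if
$$\overline{K(x)}\cap\overline{K(y)}=\bar K .$$

Suppose $Z$ is not primitive, and take a transcendental element of this intersection. Its conjugates over $K(x,y)$ also lie in the intersection, and so do the coefficients of its minimal polynomial. One of these coefficients is transcendental over $K$. So non-primitivity is equivalent to the following statement.

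> **(∗)** On a dense open $U\subseteq Z$ there is a nonconstant regular function $c$ satisfying polynomial equations $R_1(x,c)=R_2(y,c)=0$ whose leading coefficients in $c$ vanish nowhere on $U$. All these objects are defined over $K$.

By Łoś's theorem, a witness to (∗) in an ultraproduct gives witnesses in almost all factors. Thus an ultraproduct of primitive varieties of bounded complexity is primitive.

**Proposition 5.1.** *Let $Z$ be primitive over $\mathbf F$, of dimension $e$. Let $\mathbf X,\mathbf Y$ be the closures of its projections, of dimensions $a,b$. There are dense open subsets of $\mathbf X,\mathbf Y$, with sets of $\mathbf F$-points $X,Y$, such that for every definable $E\subseteq Z\cap(X\times Y)$ there are full partitions of $X$ and $Y$ with*
$$\Big\|1_E-\sum\delta_{ij}1_{X_i\times Y_j}\Big\|=O\big(q^{e-(a+b+1)/2}\big).$$
*The edge densities satisfy $\delta_{ij}=O(q^{e-a-b})$.*

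*Proof.* Put $u=e-a$, $v=e-b$ and $s=u+v$. Delete proper closed subsets from $\mathbf X$ and $\mathbf Y$, and their preimages from $Z$, so that the fibres of the two projections have dimensions at most $u$ and $v$. Choose $m\ge\max(a,1)$. Let $\mathbf W$ be the variety of walks $z_0,\dots,z_{2m}$ in $Z$ with $z_0\in\mathbf X$. Write $\operatorname{td}$ for transcendence degree over $\bar{\mathbf F}$.

A walk can be built outward from any one of its edges. That edge has transcendence degree at most $e$. Each further step adds at most $u$ from a vertex of $\mathbf X$, and at most $v$ from a vertex of $\mathbf Y$. For every choice of starting edge these bounds sum to $a+ms$. So $\dim\mathbf W\le a+ms$.

*Claim: if a walk has transcendence degree $a+ms$, then $(z_0,z_{2m})$ is generic in $\mathbf X\times\mathbf X$.*

We use a canonical-base argument familiar from stability theory. For such a walk all the bounds above are equalities. So each edge is generic in $Z$, and $z_{i+1}$ is independent of $z_0$ over $z_i$. Put $d_i=\operatorname{td}(z_0/z_i)$. Then
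$$d_i=\operatorname{td}(z_0/z_i,z_{i+1})\le d_{i+1}.$$
Suppose equality holds. Then the locus of $z_0$ over $\overline{\mathbf F(z_i,z_{i+1})}$ is defined over both $\overline{\mathbf F(z_i)}$ and $\overline{\mathbf F(z_{i+1})}$. By primitivity its minimal field of definition lies in $\bar{\mathbf F}$, so $d_i=\operatorname{td}(z_0)=a$. Thus $d_i$ increases strictly until it reaches $a$. Hence $d_{2m}=a$, which proves the claim.

Let $N\subseteq\mathbf X\times\mathbf X$ be the closure of the set of endpoint pairs whose fibre in $\mathbf W$ has dimension greater than $ms-a$. It is a proper subset, because $\dim\mathbf W\le a+ms$. By the claim, the walks with endpoints in $N$ form a variety of dimension less than $a+ms$. So for all $z_0$ in a dense open subset of $\mathbf X$, those starting at $z_0$ form a variety of dimension less than $ms$.

Choose a dense open subset of $\mathbf Y$ symmetrically. Intersecting with Galois conjugates, we may take both to be defined over $\mathbf F$. Their sets of $\mathbf F$-points $X,Y$ have dimensions $a,b$, by Lang–Weil.

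If $E\subseteq Z\cap(X\times Y)$ is definable, every heavy walk in $E$ starting in $X$ has its endpoints in $N$. So $E$ spreads on $X$, and symmetrically on $Y$. Apply (4.4). The bound on $\delta_{ij}$ follows from $|E|=O(q^e)$. ∎

*Proof of Theorem C.* We prove by induction on $e$ that the theorem holds, for every $M$, for sets $E$ with $|E|\le Mq^e$. For $e=0$, use single edges.

For the inductive step, pass to $\mathbf F$. The conclusion is preserved under disjoint unions of boundedly many edge sets. By induction it holds uniformly for sets of bounded complexity and dimension less than $e$. Each geometric component of the Zariski closure of $E$ has dense $\mathbf F$-points, so is defined over $\mathbf F$. We may therefore assume that this closure $Z$ is geometrically irreducible of dimension $e$. We may also replace $E$ by its intersection with any dense open subset of $Z$.

Suppose $Z$ is not primitive. Take $U$ and $c$ as in (∗), and assume $E\subseteq U$. The level sets of $c$ in $E$ have bounded complexity and size $O(q^{e-1})$. By the two equations in (∗), each vertex meets $O(1)$ of them. Apply the inductive hypothesis to each level set.

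Suppose $Z$ is primitive. Apply Proposition 5.1. The blocks $E_\alpha=E\cap(X_i\times Y_j)$ of dimension less than $e$ are handled by induction. For a block of dimension $e$, passing to a submatrix gives
$$\|1_{E_\alpha}-\delta_{ij}1_{X_\alpha\times Y_\alpha}\|=O(q^{e-(a+b+1)/2}).$$
Testing against constant vectors shows that replacing $\delta_{ij}$ by $\delta_\alpha$ at most doubles this norm. Finally,
$$\|\delta_\alpha1_{X_\alpha\times Y_\alpha}\|=\frac{|E_\alpha|}{\sqrt{|X_\alpha||Y_\alpha|}}\gg q^{e-(a+b)/2}.\qquad∎$$

## 6. Groups

For a function $f$ on a finite group $G$, let $\lambda(f)$ be the matrix $f(xy^{-1})$. This is the action of $f$ in the regular representation. Hence $\|\sum f(g)\pi(g)\|\le\|\lambda(f)\|$ for every unitary representation $\pi$.

**Lemma 6.1.** *Let $G$ be a definable group over $\mathbf F$, and let $D\subseteq G$ be definable with $\dim D\le u$. Suppose the graph $\{(x,y):xy^{-1}\in D\}$ spreads on $G$, with $v=u$. Then there is a definable normal subgroup $H$ of finite index such that, for every $g\in G$,*
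$$\Big\|\lambda\Big(1_{D\cap gH}-\frac{|D\cap gH|}{|H|}1_{gH}\Big)\Big\|=O(q^{u-1/2}).$$

*Proof.* The graph is invariant under right translation, so $\beta(x,x')=\beta_0(xx'^{-1})$ for some $\beta_0$. Apply the main theorem of [PSto] to each level set $D'$ of $\beta_0$. It gives a definable normal subgroup of finite index such that the graph $xy^{-1}\in D'$ is $o(1)$-quasirandom between any two of its cosets. Equivalently, the indicator of this graph minus its block averages has sum $o(|G|^2)$ on every rectangle.

Let $H$ be the intersection of these subgroups. By (4.2), the projection $\Pi=\lambda(1_H/|H|)$ satisfies $\|(1-\Pi)B\|=o(1)$. Proposition 4.1(2) now gives $\|\lambda(f)\|=O(q^{u-1/2})$, where
$$f(x)=1_D(x)-|D\cap xH|/|H|.$$
The matrix $\lambda(f1_{gH})$ consists of the blocks $gyH\times yH$ of $\lambda(f)$. These blocks have disjoint rows and disjoint columns, so $\|\lambda(f1_{gH})\|\le\|\lambda(f)\|$. ∎

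*Proof of Theorem B(2).* With $u=\dim G$ and $m=1$ there are no heavy walks. Apply Lemma 6.1 to the coset $Hg^{-1}$ and translate on the right by $g$. The resulting function is supported on $H$, where it equals $1_{H\cap Dg}$ minus a constant. Every irreducible representation of $H$ occurs in the regular representation of $G$, and the nontrivial ones annihilate constants. ∎

*Proof of Theorem D(1).* Work over $\mathbf F$ and induct on $u=\dim D$. For $u=0$, use singletons and trivial subgroups. In the inductive step we may partition $D$ into finitely many definable sets, translate them on the left, and set aside pieces of smaller dimension.

By [HP, Theorem C], $G$ is definably virtually isogenous to the group of $\mathbf F$-points of an algebraic group. So there are a definable subgroup $G_1\le G$ of finite index, an algebraic group $\mathbf G$ over $\mathbf F$, and a definable homomorphism $\phi:G_1\to\mathbf G(\mathbf F)$ with finite kernel. (If the isogeny is given as a finite-to-finite correspondence, take the Zariski closure of its image and divide by the finite subgroup corresponding to $1\in G$.)

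After partitioning and translating, we may assume that $1\in D\subseteq G_1$ and that the Zariski closure $V$ of $\phi(D)$ is geometrically irreducible of dimension $u$. By [B, Proposition 2.2], $V$ generates a closed connected $\mathbf F$-subgroup $\mathbf H$, and for some $m$ the map
$$\omega:V^{2m}\to\mathbf H,\qquad(g_i)\mapsto g_1g_2^{-1}\cdots g_{2m-1}g_{2m}^{-1}$$
is dominant. Outside a proper closed subset $N\subset\mathbf H$, its fibres have dimension at most $2mu-\dim\mathbf H$.

The definable group $G'=\phi^{-1}(\mathbf H(\mathbf F))$ contains $D$ and has dimension $a\le\dim\mathbf H$. In the graph $xy^{-1}\in D$ on $G'$, walks from $x$ to $x'$ correspond to tuples $(d_i)\in D^{2m}$ with
$$d_1d_2^{-1}\cdots d_{2m-1}d_{2m}^{-1}=xx'^{-1}.$$
As $\phi$ is finite-to-one, a heavy walk has $(\phi(d_i))\in\omega^{-1}(N)$. This variety has dimension less than $2mu$. So the graph spreads on $G'$.

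Apply Lemma 6.1 in $G'$. The pieces $D\cap gH$ of dimension $u$ have size $\gg q^u$, so they satisfy the required estimate. The other pieces are handled by induction. ∎

*Proof of Theorem D(2).* Irreducibility and the condition on cosets pass to the ultraproduct by Łoś's theorem. The condition on cosets says that $VV^{-1}$ generates $\mathbf G$. So $\omega:V^{2m}\to\mathbf G$ is dominant for some $m$. As above, Lemma 6.1 applies to $G=\mathbf G(\mathbf F)$ and $D=V(\mathbf F)$, with $u=\dim V$.

If $\pi$ is irreducible and $|\pi(G)|>[G:H]$, then $\pi$ is nontrivial on the normal subgroup $H$. It therefore has no nonzero $H$-fixed vector, and its sum over each coset of $H$ vanishes. Sum the estimate of Lemma 6.1 over the cosets. ∎

## 7. Surfaces and expanding polynomials

The passage to a graph on pairs, and the use of the group configuration, follow Elekes and Szabó [ES]. Let $d=\deg V$. On $V^0$, any two coordinates determine the third up to $d$ choices. So the variety
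$$\mathbf Q=\{(x,x',y,y',z):(x,y,z),(x',y',z)\in V^0\}$$
has dimension at most $3$.

**Lemma 7.1.** *Suppose $V$ is not group-like. Take a three-dimensional geometric component of $\mathbf Q$, and let $Z\subset\mathbb A^2\times\mathbb A^2$ be the closure of its image in the coordinates $(x,x';y,y')$. Then $\dim Z=3$, both projections of $Z$ are dominant, and $Z$ is primitive.*

*Proof.* Take a generic point of the component. Each of $(x,x',z)$ and $(y,y',z)$ determines it up to finitely many choices, so each is algebraically independent. Also $z$ is algebraic over $(x,y)$. This proves the first two assertions, and shows that $(x,y,z)$ and $(x',y',z)$ are generic in $V$.

Suppose a transcendental $c$ is algebraic over both $(x,x')$ and $(y,y')$. If $c$ were interalgebraic with $x$, then $x$, and hence $z$, would be algebraic over $(y,y')$. This is false. By symmetry, $c$ is independent of each of $x,x',y,y'$. Therefore each of the four triples
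$$\{x,y,z\},\quad\{x',y',z\},\quad\{x,x',c\},\quad\{y,y',c\}$$
is pairwise independent and has transcendence degree $2$.

Any other triple of these six elements contains two elements of a listed triple and one element outside it. Its algebraic closure then contains all six elements, so it is independent.

This is a group configuration in which every point has dimension one. Hrushovski's group configuration theorem [P, Chapter 5, §4], applied in algebraically closed fields, gives a connected one-dimensional algebraic group after an independent extension of the base field. It also gives generic elements $\xi,\eta$ of this group such that $x,y,z$ are interalgebraic with $\xi,\eta,\xi+\eta$. So $V$ is group-like, a contradiction. ∎

*Proof of Theorem E.* The components of $\mathbf Q$ and the varieties $Z$ have bounded number and complexity. By Lemma 7.1 and §5, the varieties $Z$ remain primitive when we pass to $\mathbf F$. For real functions on $F$, put
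$$\Lambda(f,g,h)=\sum_{(x,y,z)\in V^0(F)}f(x)g(y)h(z).$$
We shall find a full partition of the field such that
$$|\Lambda(f,g,h)|\ll q^{1/4}\|f\|\|g\|\|h\|\quad\text{whenever }\Pi f=0.\tag{7.1}$$
By symmetry there are then such partitions for all three variables, and so
$$\Lambda(f,g,h)=\Lambda(\Pi_1f,\Pi_2g,\Pi_3h)+O(q^{1/4}\|f\|\|g\|\|h\|).$$
The theorem follows on taking indicator functions.

By Cauchy–Schwarz in $z$, (7.1) follows from
$$\sum_{\mathbf Q(F)}f(x)f(x')g(y)g(y')\ll q^{1/2}\|f\|^2\|g\|^2.\tag{7.2}$$

*Sets of small dimension.* Let $\Sigma\subseteq\mathbf Q(\mathbf F)$ be definable of dimension at most $2$. Put
$$\rho(z)=\sum_{x,y:\,(x,y,z)\in V^0}f(x)^2g(y)^2,\qquad\text{so that}\qquad\sum_z\rho(z)\le d\|f\|^2\|g\|^2.$$
By Cauchy–Schwarz, the fibre $\Sigma_z$ contributes at most $|\Sigma_z|^{1/2}\rho(z)$ in absolute value. By [CDM], $|\Sigma_z|=O(q)$ for all but $O(1)$ values of $z$. Each exceptional $z$ contributes at most
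$$\Big(\sum_{x,y:\,(x,y,z)\in V^0}|f(x)g(y)|\Big)^2\le d^2\|f\|^2\|g\|^2,$$
by the Schur test. So the contribution of $\Sigma$ is acceptable in (7.2).

*The main components.* We may thus discard components of dimension at most $2$ and intersections of components. This removes all rational points of components not defined over $\mathbf F$. In each remaining component, we may also discard the points not lying above the set $X\times Y$ of Proposition 5.1.

The counting measure on what remains of a component projects to a sum of at most $d$ indicators of definable sets $E\subseteq Z\cap(X\times Y)$. Apply Proposition 5.1 with $e=3$ and $a=b=2$. Each $E$ contributes
$$\sum_{i,j}\delta_{ij}\langle f\otimes f,1_{X_i}\rangle\langle g\otimes g,1_{Y_j}\rangle+O(q^{1/2}\|f\|^2\|g\|^2),\qquad\delta_{ij}=O(1/q).$$
Trivially $|\langle g\otimes g,1_{Y_j}\rangle|\le q\|g\|^2$.

Now regard each of the finitely many sets $X_i\subseteq\mathbf F\times\mathbf F$ as a dense graph. Proposition 4.1, with $u=v=m=1$, gives one full partition of $\mathbf F$ for which all the matrices $(1-\Pi)1_{X_i}$ have norm $O(q^{1/2})$. If $\Pi f=0$, then $|\langle f\otimes f,1_{X_i}\rangle|\ll q^{1/2}\|f\|^2$. This proves (7.2). ∎

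Corollary F needs the following algebraic fact. It is essentially known from [ER] and [T], and we include a proof.

**Lemma 7.2.** *Let $P$ involve both variables and have degree at most $d$, in characteristic sufficiently large in terms of $d$. If the surface $z=P(x,y)$ is group-like, then $P$ has one of the two forms in Corollary F.*

*Proof.* Take independent generic copies $(x',\xi')$ and $(y',\eta')$ of $(x,\xi)$ and $(y,\eta)$ over $L$. The four values $P(x,y)$, $P(x,y')$, $P(x',y)$, $P(x',y')$ are algebraic over the four sums $\xi+\eta,\dots,\xi'+\eta'$, which have transcendence degree $3$. So the Jacobian of the four values vanishes:
$$P_x(x,y)P_x(x',y')P_y(x,y')P_y(x',y)=P_y(x,y)P_y(x',y')P_x(x,y')P_x(x',y).$$
We show that this identity forces one of the two forms, with all degrees at most $d$. This is a first-order statement, so by the Lefschetz principle it suffices to prove it over $\mathbb C$.

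Specializing $x',y'$ gives $P_x/P_y=g(x)/h(y)$ for nonzero rational functions $g,h$. By the polynomial form of Lüroth's theorem, $P=Q(R)$ for polynomials $Q,R$ with $\mathbb C(R)$ algebraically closed in $\mathbb C(x,y)$. Put $\kappa=g(x)/R_x=h(y)/R_y$. The form $\kappa\,dR=g\,dx+h\,dy$ is closed, so $d\kappa\wedge dR=0$. Hence $\kappa=\kappa_0(R)$ for a rational function $\kappa_0$.

If $\kappa_0$ is constant, then $R_{xy}=0$ and $P$ has the additive form. Otherwise $\kappa_0$ has order $j\ne0$ at some $\tau\in\mathbb C$. Suppose $R-\tau$ has an irreducible factor involving both variables, of multiplicity $k$. Comparing orders along it in $\kappa_0(R)R_x=g(x)$ gives $jk+k-1=0$. This forces $j=0$, a contradiction. So $R-\tau$ is a polynomial in $x$ times a polynomial in $y$, and $P$ has the multiplicative form. ∎

*Proof of Corollary F.* The hypothesis implies that $P$ involves both variables. By Lemma 7.2, Theorem E applies to the surface $z=P(x,y)$. Take $A_3=P(A_1,A_2)$. The removed lines contain $O_d(|A_1|+|A_2|)$ of the $|A_1||A_2|$ points of the surface above $A_1\times A_2$. If $|A_1|$ and $|A_2|$ are large enough in terms of $d$, then
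$$|A_1||A_2|\ll_d\frac{|A_1||A_2||A_3|}{q}+q^{1/4}\sqrt{|A_1||A_2||A_3|}.$$
Hence $|A_3|\gg_d q$ or $|A_3|\gg_d|A_1||A_2|/\sqrt q$. ∎
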